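\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Stably ergodic group actions of class $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed connected manifold carries a finitely generated group action that is stably ergodic among all $C^1$ actions if and only if its dimension is at least two. Two generators suffice, and the perturbations need neither preserve volume nor have a H\"older derivative. The existence proof rests on a criterion that uses no distortion estimate: an ergodic action is stably ergodic as soon as its lift to the cosphere bundle has no measure that transforms by the Jacobian. On the circle such a measure always exists, and there we show that non-ergodic actions are dense.
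\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A group of diffeomorphisms of a closed manifold is ergodic if every invariant measurable set has zero or full volume. The volume itself need not be invariant. Stable ergodicity, that is, the persistence of this property when the generators are perturbed, has been studied since the work of Anosov \cite{An}. For groups acting on the circle it follows from minimality and expansion, by an argument of Sullivan (see \cite{DKN}, and \cite{BFMS} for conformal actions). For smooth volume-preserving actions it was obtained by Dolgopyat and Krikorian \cite{DK} and by DeWitt and Dolgopyat \cite{DD}. Without an invariant volume, the most general result we know is due to Fakhari, Nassiri and Rajabzadeh \cite{FNR}: every closed manifold carries a finitely generated action that is stably ergodic among actions of class $C^{1+\alpha}$.

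All these results concern maps whose derivative is at least H\"older continuous. In class $C^1$ the control of distortion is lost, and so are some of its standard consequences. There are non-ergodic $C^1$ expanding maps that preserve Lebesgue measure \cite{Qu}, and non-ergodic minimal $C^1$ circle diffeomorphisms \cite{KM}. The positive theorems of Avila, Crovisier and Wilkinson \cite{ACW} and of Tang and Li \cite{TL}, for a single volume-preserving $C^1$ map, give residual sets rather than open ones. As far as we know, the following problem has remained open on every manifold: \emph{is there a finitely generated action all of whose $C^1$-small perturbations of class $C^1$ are ergodic?}

We solve this problem for all closed manifolds. The answer is yes in dimension at least two (Theorem \ref{theo:main}) and no on the circle (Theorem \ref{theo:circle}). Corollaries \ref{coro:torus} and \ref{coro:sphere} give algebraic examples. The positive answer comes from a general criterion (Theorem \ref{theo:criterion}), whose proof has three steps: (1) the Hahn--Banach theorem turns the absence of a certain measure on the cosphere bundle into a strict inequality between symbols; (2) quantization turns this into an inequality between quadratic forms on $L^2$; (3) Calder\'on's commutator theorem shows that the latter survives perturbations that are only Lipschitz-small. No long composition of the generators is ever estimated.

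These steps have precedents. The absence of an invariant measure on projective space is the classical source of the spectral gap of $SL_2(\Z)$ on the torus \cite{Bu}. DeWitt and Dolgopyat \cite{DD} use pseudodifferential operators to prove an essential spectral gap for smooth conservative random systems. Commutators of singular integrals with Lipschitz vector fields appear in the study of mixing flows \cite{HSSS,Le}. On the circle, we lock a sign from each scale to the next, as in the model of Bramson and Kalikow \cite{BK} that underlies \cite{Qu}. We keep the limit non-trivial by summing the distances between consecutive approximations, as Gallesco, Gallo and Takahashi \cite{GGT} do for $g$-measures. The use of F{\o}lner averages to build $C^1$ conjugacies is found in Navas \cite{Na}.

Section \ref{sec:main} contains the definitions and the statements. Section \ref{sec:tools} collects three lemmas. Theorem \ref{theo:main} and the corollaries are deduced from the criterion in Section \ref{sec:proof1}, and Theorems \ref{theo:criterion} and \ref{theo:circle} are proved in Section \ref{sec:proof2}.

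\section{Notation, definitions and main results}\label{sec:main}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $n$, with normalized volume $m$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $L^2(m)$, and $\|u\|_{-1}=\|(1+\Delta)^{-1/2}u\|$, where $\Delta\geq0$ is the Laplacian. The Jacobian of a bi-Lipschitz map $g$ is $J_g=|\det Dg|$. The letter $C$ denotes constants that may change from line to line.

Let $\Diff^1(M)$ be the group of all $C^1$ diffeomorphisms of $M$, with the $C^1$ topology. A tuple $\bg=(g_1,\dots,g_k)$ is \emph{ergodic} if every $u\in L^2(m)$ with $u\circ g_i=u$ for all $i$ is constant. Equivalently, every measurable set invariant under the group generated by $\bg$ has measure $0$ or $1$. The tuple is \emph{stably ergodic in $\Diff^1(M)$} if it has a neighborhood in $\Diff^1(M)^k$ that consists of ergodic tuples.

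We will prove a stronger property. Let $\cN_\epsilon$ be the set of maps $x\mapsto\exp_xv(x)$, where $v$ is a Lipschitz vector field with $\|v\|_{W^{1,\infty}}<\epsilon$. We only consider small $\epsilon$. These maps are then homeomorphisms whose bi-Lipschitz constants and Jacobians are $1+O(\epsilon)$. The set
\[
\cU_\epsilon(\bg)=\{(h_1\circ g_1,\dots,h_k\circ g_k):\ h_1,\dots,h_k\in\cN_\epsilon\}
\]
contains a neighborhood of $\bg$ in $\Diff^1(M)^k$. We say that $\bg$ has a \emph{stable gap} if there are $\epsilon>0$ and $C$ such that
\begin{equation}\label{eq:gap}
\Big\|u-\int u\,dm\Big\|\leq C\sum_{i=1}^k\|u\circ f_i-u\|
\qquad\text{for all }\bff\in\cU_\epsilon(\bg),\ u\in L^2(m).
\end{equation}
A tuple with a stable gap is stably ergodic in $\Diff^1(M)$.

\begin{theo}\label{theo:main}
Let $n\geq2$. Every $C^\infty$ neighborhood of $(\id,\id)$ contains a pair of smooth diffeomorphisms with a stable gap. In particular, $\Diff^1(M)^2$ contains a non-empty open set of ergodic pairs.
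\end{theo}

The same method applies to familiar algebraic actions.

\begin{coro}\label{coro:torus}
Let $A_1,\dots,A_k\in GL_n(\Z)$, and suppose that their transposes have no common invariant probability measure on the projective space of $\R^n$. Then their action on $\T^n$ has a stable gap.
\end{coro}

For instance, every pair of $C^1$ diffeomorphisms of $\T^2$ close enough to the shears $(x,y)\mapsto(x+y,y)$ and $(x,y)\mapsto(x,x+y)$ is ergodic. The next examples have no invariant volume. Actions of this kind were shown in \cite{FNR} to be stably ergodic in class $C^{1+\alpha}$.

\begin{coro}\label{coro:sphere}
Let $n\geq2$, and let $A_1,\dots,A_k$ generate a dense subgroup of $SL_{n+1}(\R)$. Then their action $x\mapsto A_ix/|A_ix|$ on $S^n$ has a stable gap.
\end{coro}

Inequality (\ref{eq:gap}) also rules out sets that are only forward invariant, which is the usual notion of ergodicity for semigroups.

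\begin{coro}\label{coro:semigroup}
Let $(f,g)$ be as in Theorem \ref{theo:main}. If $(f_1,f_2,f_3,f_4)\in\Diff^1(M)^4$ is close enough to $(f,f^{-1},g,g^{-1})$, then every measurable set $A$ with $f_i(A)\subset A$ for all $i$ has measure $0$ or $1$.
\end{coro}

To state the criterion, let $S^*M=(T^*M\setminus0)/\R_{>0}$ be the cosphere bundle. A diffeomorphism $g\in\Diff^1(M)$ acts on it by the homeomorphism $\hat g(x,\xi)=(gx,\xi\circ(D_xg)^{-1})$. For $p\in C(S^*M)$ we put
\[
L_gp(x,\xi)=J_g(x)\,p(\hat g(x,\xi)).
\]
A finite Borel measure $\nu$ on $S^*M$ is \emph{$J$-conformal} for $g$ if $\int L_gp\,d\nu=\int p\,d\nu$ for all $p$. Equivalently, $\nu(\hat gE)=\int_EJ_g\,d\nu$ for all Borel sets $E$. It is $J$-conformal for a tuple if it is so for each entry. We have $L_{g\circ h}=L_hL_g$, and $g\mapsto L_gp$ is continuous. Hence the maps for which a given $\nu$ is $J$-conformal form a closed subgroup of $\Diff^1(M)$.

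\begin{theo}\label{theo:criterion}
Suppose that $\bg\in\Diff^1(M)^k$ has no $J$-conformal probability measure. Then there are $\epsilon>0$ and $C$ such that
\begin{equation}\label{eq:fredholm}
\|u\|\leq C\Big(\sum_{i=1}^k\|u\circ f_i-u\|+\|u\|_{-1}\Big)
\qquad\text{for all }\bff\in\cU_\epsilon(\bg),\ u\in L^2(m).
\end{equation}
The tuples in $\cU_\epsilon(\bg)$ have a finite and uniformly bounded number of ergodic components. If moreover $\bg$ is ergodic, then it has a stable gap.
\end{theo}

On the circle $\T=\R/\Z$ we have $S^*\T=\T\times\{\pm1\}$, and the uniform measure is $J$-conformal for every diffeomorphism. So the criterion never applies there. The last theorem shows that no other method can succeed.

\begin{theo}\label{theo:circle}
For every $k\geq1$, the non-ergodic tuples are dense in $\Diff^1(\T)^k$. Consequently, a closed connected manifold $M$ carries a tuple that is stably ergodic in $\Diff^1(M)$ if and only if $\dim M\geq2$.
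\end{theo}

\section{Quadratic forms and almost invariant functions}\label{sec:tools}

\subsection*{Quadratic forms under Lipschitz perturbations}

Let $\Psi^r$ be the space of classical pseudodifferential operators of order $r$ on $M$. For $P\in\Psi^0$ we put $q_P(u)=\operatorname{Re}\langle Pu,u\rangle$. We use the following known facts.

\begin{itemize}
\item[(F1)] Operators in $\Psi^0$ are bounded on $L^2$, and every smooth function on $S^*M$ is the principal symbol of one of them. If $P\in\Psi^0$ and $Y$ is a smooth vector field, then $PY\in\Psi^1$ and $[P,Y]\in\Psi^0$.
\item[(F2)] If $P\in\Psi^0$ has principal symbol $p$ and $g$ is a smooth diffeomorphism, then $u\mapsto(P(u\circ g^{-1}))\circ g$ is in $\Psi^0$ and has principal symbol $p\circ\hat g$.
\item[(F3)] (G{\aa}rding's inequality.) If $P\in\Psi^0$ has a real principal symbol that is at least $3$, then $q_P(u)\geq2\|u\|^2-C\|u\|_{-1}^2$ for some $C$ and all $u$.
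\item[(F4)] (Calder\'on, Coifman--Meyer.) If $R\in\Psi^1$, there is $C$ such that $\|R(au)-aRu\|\leq C\|a\|_{W^{1,\infty}}\|u\|$ for all smooth functions $a$ and $u$.
\end{itemize}

For (F1)--(F3) see \cite[Section 18.1]{Ho}. For (F4) see \cite{Ca,CM} or \cite[Section 3.6]{Ta}. By (F2) and a change of variables, if $g$ is smooth then
\begin{equation}\label{eq:egorov}
q_P(u\circ g^{-1})=q_{P^g}(u),\qquad\text{where}\quad P^gu=J_g\cdot(P(u\circ g^{-1}))\circ g,
\end{equation}
and $P^g\in\Psi^0$ has principal symbol $L_gp$.

The operator $u\mapsto u\circ h^{-1}$ does not tend to the identity in norm as $h\to\id$. The first lemma says that it nevertheless changes $q_P$ very little.

\begin{lemma}\label{lem:commutator}
For every $P\in\Psi^0$ there is $C_P$ such that, for all small $\epsilon$, all $h\in\cN_\epsilon$ and all $u\in L^2(m)$,
\[
|q_P(u\circ h^{-1})-q_P(u)|\leq C_P\,\epsilon\,\|u\|^2 .
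\]
\end{lemma}

\begin{proof}
We first show that every smooth vector field $X$ satisfies
\begin{equation}\label{eq:commutator}
\|[P,X]u\|\leq C\|X\|_{W^{1,\infty}}\|u\|\qquad(u\text{ smooth}).
\end{equation}
Using a partition of unity, write $X=\sum_ja_jY_j$. Here the $Y_j$ form a fixed finite family of smooth vector fields, and $\|a_j\|_{W^{1,\infty}}\leq C\|X\|_{W^{1,\infty}}$. For each term,
\[
[P,aY]u=[PY,a]u-P((Ya)u)+a[P,Y]u .
\]
The first summand is bounded by (F4), and the other two by (F1). This gives (\ref{eq:commutator}).

Now let $h(x)=\exp_xv(x)$, and suppose for the moment that $v$ and $u$ are smooth. For $0\leq t\leq1$ put
\[
h_t(x)=\exp_x(tv(x)),\qquad X_t=(\partial_th_t)\circ h_t^{-1},\qquad u_t=u\circ h_t^{-1}.
\]
The maps $h_t$ are uniformly bi-Lipschitz, so $\|X_t\|_{W^{1,\infty}}\leq C\epsilon$ and $\|u_t\|\leq C\|u\|$. Since $\partial_tu_t=-X_tu_t$, integration by parts gives
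\[
\frac{d}{dt}\langle Pu_t,u_t\rangle
=\big\langle[X_t,P]u_t+(\operatorname{div}X_t)Pu_t,\ u_t\big\rangle .
\]
By (\ref{eq:commutator}), the right-hand side is at most $C\epsilon\|u\|^2$ in absolute value. Integrating in $t$ proves the lemma in this case, and by density for all $u\in L^2(m)$.

If $v$ is only Lipschitz, it is a uniform limit of smooth fields $v_j$ with $\|v_j\|_{W^{1,\infty}}\leq C\epsilon$. The corresponding maps $h_j$ are uniformly bi-Lipschitz and converge uniformly to $h$. Hence $u\circ h_j^{-1}\to u\circ h^{-1}$ in $L^2$, and the estimate passes to the limit.
\end{proof}

\subsection*{A local family without $J$-conformal measures}

Every point of $M$ has coordinates in which $m$ is Lebesgue measure. By a \emph{chart ball} we mean a ball $D=B(0,3\rho)$ whose closure lies in such a chart, and we write $D'=B(0,\rho)$. Fix a smooth function $\chi$, compactly supported in $D$ and equal to $1$ on $B(0,2\rho)$. Consider the $n^2$ vector fields
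\[
\chi\,\partial_a\quad(1\leq a\leq n),\qquad\chi\,x_a\partial_b\quad(a\neq b).
\]
For $t>0$, let $\mathcal F_t(D)$ be the set of their time-$t$ maps and their time-$\sqrt2\,t$ maps.

\begin{lemma}\label{lem:local}
Let $n\geq2$ and $t>0$.
\begin{itemize}
\item[(a)] If $u\in L^2(m)$ is invariant under $\mathcal F_t(D)$, then $u$ is almost everywhere constant on $D'$.
\item[(b)] If $\nu$ is $J$-conformal for $\mathcal F_t(D)$, then $\nu(S^*D')=0$.
\end{itemize}
\end{lemma}

\begin{proof}
For each of the flows, the set of times that leave $u$ invariant is a closed subgroup of $\R$ containing $t$ and $\sqrt2\,t$. So it is all of $\R$. The same holds for the times at which $\nu$ is $J$-conformal. For small times, the flows act near $\overline{D'}$ by translations and linear shears, with Jacobian $1$.

Invariance under small translations shows that the distributional gradient of $u$ vanishes on $D'$. This proves (a).

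Identify $S^*D'$ with $D'\times S^{n-1}$. The same argument, applied to the measures $\nu(\,\cdot\times E)$ for Borel sets $E\subset S^{n-1}$, shows that $\nu=m\otimes\omega$ over $D'$ for some finite measure $\omega$ on $S^{n-1}$. Next test the $J$-conformality of $\nu$ under the shear $x_b\mapsto x_b+sx_a$ against functions $\alpha(x)\beta(\xi)$, with $\alpha$ compactly supported in $D'$. We find that $\omega$ is invariant under the map of $S^{n-1}$ induced by $\xi_a\mapsto\xi_a-s\xi_b$. This holds for small $s$, and hence for all $s$.

On the set $\{\xi_b\neq0\}$ this map translates the ratio $\xi_a/\xi_b$ by $-s$. Since $\omega$ is finite, $\omega\{\xi_b\neq0\}=0$. As $n\geq2$, this applies to every $b$, and so $\omega=0$.
\end{proof}

\subsection*{Almost invariant functions on the circle}

In dimension one the affine group is amenable. This provides functions that are almost invariant \emph{uniformly} and are close to $\pm1$ on most of the circle. We identify functions on $\T$ with $1$-periodic functions on $\R$, and write $\|\cdot\|_1$ for the norm of $L^1(\T)$.

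\begin{lemma}\label{lem:affine}
Let $\mathcal A$ be a finite set of maps $x\mapsto ax+b$ with $a,b\in\Q$ and $a\neq0$, and let $\eta>0$. There are an integer $N_0\geq1$ and a function $\Phi\in C(\T)$ with
\[
|\Phi|\leq1,\qquad\int\Phi\,dm=0,\qquad\int(1-|\Phi|)\,dm<\eta,
\]
such that, for every positive multiple $N$ of $N_0$, the function $\varphi(x)=\Phi(Nx)$ satisfies $|\varphi(\gamma x)-\varphi(x)|<\eta$ for all $x\in\R$ and $\gamma\in\mathcal A$.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_r$, with $r\geq1$, be primes that include all those occurring in the slopes $a$. Put
\[
F_L=\{p_1^{e_1}\cdots p_r^{e_r}:0\leq e_i<L\}.
\]
For every positive rational $c$ composed of these primes, $\#(cF_L\triangle F_L)/\#F_L\to0$ as $L\to\infty$. Fix $F=F_{L_0}$ such that $\#(|a|F\triangle F)<\eta\,\#F$ for all the slopes $a$. Put $\eta'=\eta/8$.

We first find an even measurable function $\psi:\T\to\{\pm1\}$ with
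\begin{equation}\label{eq:psi}
\Big|\int\psi\,dm\Big|<\eta',\qquad m\{x:\psi(lx)\neq\psi(x)\}<\eta'\quad(l\in F).
\end{equation}
Choose $s>0$ such that a standard Gaussian variable lies in $[-s,s]$ with probability less than $\eta'/4$. The function
\[
S(x)=\Big(\frac2{\#F_L}\Big)^{1/2}\sum_{j\in F_L}\cos2\pi jx
\]
has mean $0$ and variance $1$, and $\|S(l\,\cdot)-S\|^2=\#(lF_L\triangle F_L)/\#F_L$. Fix $L$ so that this is less than $s^2\eta'/2$ for all $l\in F$. For integers $R$ and $q$, let
\[
\Sigma(x)=R^{-1/2}\sum_{j=1}^RS(q^jx).
\]
For $q$ large the summands involve disjoint sets of frequencies, so that $\|\Sigma(l\,\cdot)-\Sigma\|=\|S(l\,\cdot)-S\|$. Moreover, as $q\to\infty$, the law of $(qx,\dots,q^Rx)$ tends to Haar measure on $\T^R$. By the central limit theorem we can therefore choose $R$, and then $q$, so that
\[
m\{|\Sigma|\leq s\}<\eta'/2,\qquad|m\{\Sigma>0\}-m\{\Sigma\leq0\}|<\eta'.
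\]
Let $\psi=1$ where $\Sigma>0$, and $\psi=-1$ elsewhere. If $\psi(lx)\neq\psi(x)$, then $|\Sigma(x)|\leq s$ or $|\Sigma(lx)-\Sigma(x)|\geq s$. Chebyshev's inequality now gives (\ref{eq:psi}).

Take an even continuous $\psi_0$ with $|\psi_0|\leq1$ and $\|\psi_0-\psi\|_1<\eta'$. Its mean $c$ satisfies $|c|<2\eta'$. The function $\psi_1=(\psi_0-c)/(1+|c|)$ is even, has mean zero, is bounded by $1$, and satisfies $\|\psi_1-\psi\|_1\leq5\eta'$. Define
\[
\Phi(x)=\frac1{\#F}\sum_{l\in F}\psi_1(lx).
\]
Then $|\Phi|\leq1$ and $\Phi$ has mean zero. By (\ref{eq:psi}), $\|\Phi-\psi\|_1\leq7\eta'<\eta$, which bounds $\int(1-|\Phi|)\,dm$.

Finally let $N_0$ be a common denominator of the numbers $b$. Since $\psi_1$ is even and $1$-periodic,
\[
\varphi(ax+b)=\frac1{\#F}\sum_{l\in|a|F}\psi_1(lNx).
\]
This differs from $\varphi(x)$ by at most $\#(|a|F\triangle F)/\#F<\eta$.
\end{proof}

\section{Proof of Theorem \ref{theo:main} and Corollaries \ref{coro:torus}, \ref{coro:sphere}, \ref{coro:semigroup}}\label{sec:proof1}

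We use Theorem \ref{theo:criterion}, whose proof is in the next section. To obtain a stable gap it is enough to check that the tuple is ergodic and has no $J$-conformal probability measure.

\begin{proof}[Proof of Theorem \ref{theo:main}]
Finitely many families $\mathcal F_t(D)$ would do. We store all of them in a single diffeomorphism $g$, along the orbits of a gradient map $f$.

Let $\theta$ be a Morse function on $M$, with critical set $Z$. Let $f$ be the time-$\tau$ map of the flow of $-\nabla\theta$, where $\tau>0$ is as small as we wish. Choose open neighborhoods $O_z$ of the points $z\in Z$, with disjoint closures, so small that $f(O_z)\cap O_{z'}=\emptyset$ for $z\neq z'$. Put $K=M\setminus\bigcup_zO_z$.

The $f$-orbit of every $x\notin Z$ meets $K$. Indeed, otherwise it would stay in a single $O_z$. It would then converge to $z$ in both directions of time, which is impossible because $\theta$ decreases strictly along it.

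There is $\delta>0$ such that $\theta-\theta\circ f\geq3\delta$ on a compact neighborhood $K'$ of $K$ that does not meet $Z$. Choose a finite family $\mathcal D$ of chart balls $D$ with $\overline D\subset K'$, such that $\theta$ oscillates by less than $\delta$ on each $\overline D$ and the balls $D'$ cover $K$.

List the elements of all the families $\mathcal F_t(D)$, $D\in\mathcal D$, as $\phi_1,\dots,\phi_s$. Let $D_i$ be the ball that belongs to $\phi_i$; the balls are repeated in this list. Choose the order so that $\min_{\overline{D_i}}\theta$ is non-increasing in $i$. For $i<j$,
\[
\max_{f^{j-i}(\overline{D_j})}\theta\ \leq\ \max_{\overline{D_j}}\theta-3\delta\ <\ \min_{\overline{D_j}}\theta\ \leq\ \min_{\overline{D_i}}\theta .
\]
Thus the compact sets $f^i(\overline{D_i})$ are pairwise disjoint. They do not meet $Z$ and do not depend on $t$.

Define $g=f^i\phi_if^{-i}$ on $f^i(D_i)$, for $1\leq i\leq s$. In a neighborhood of $Z$ disjoint from these sets, let $g$ be a compactly supported diffeomorphism close to the identity with $g(Z)\cap Z=\emptyset$. Elsewhere let $g$ be the identity. Taking $t$ small makes $g$ as close to the identity as we wish in the $C^\infty$ topology.

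Let $\Gamma$ be the group generated by $f$ and $g$. Every $\Gamma$-orbit leaves $Z$ and therefore meets $K$. Hence
\begin{equation}\label{eq:cover}
M=\bigcup_{w\in\Gamma}\ \bigcup_{D\in\mathcal D}w(D').
\end{equation}
The element $f^{-i}gf^i\in\Gamma$ preserves $D_i$ and agrees with $\phi_i$ on it, and $\phi_i$ is the identity outside a compact subset of $D_i$. It follows that every $\Gamma$-invariant function is invariant under $\phi_i$. Likewise, every measure that is $J$-conformal for $\Gamma$ is $J$-conformal for $\phi_i$.

Let $u\in L^2(m)$ be $\Gamma$-invariant. By Lemma \ref{lem:local}(a) it is almost everywhere constant on each $D'$, and so on each of the open sets in (\ref{eq:cover}). As $M$ is connected, $u$ is constant.

Let $\nu$ be $J$-conformal for $\Gamma$. By Lemma \ref{lem:local}(b) it vanishes over each $D'$, and so over each of the countably many sets in (\ref{eq:cover}). Thus $\nu=0$. Theorem \ref{theo:criterion} now shows that $(f,g)$ has a stable gap.
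\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:torus}]
The Jacobians are equal to $1$, and $A_i$ acts on $S^*\T^n=\T^n\times S^{n-1}$ through its inverse transpose in the second factor. A $J$-conformal probability measure would therefore project to an invariant one on projective space, which is excluded.

For the same reason, the group generated by the transposes has no finite orbit in $\Z^n\setminus\{0\}$. The Fourier coefficients of an invariant $L^2$ function are constant along these orbits. So they vanish away from $0$, and the action is ergodic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:sphere}]
By density, an invariant $L^2$ function is invariant under all of $SL_{n+1}(\R)$. This group is transitive on $S^n$, so the function is constant.

Similarly, a $J$-conformal probability measure $\nu$ would be $J$-conformal for all of $SL_{n+1}(\R)$. The rotations act transitively on $S^*S^n$ with Jacobian $1$, so $\nu$ would be the Liouville measure. The Jacobian of $\hat g$ for this measure is $J_g(x)\,j_g(x,\xi)$, where $j_g$ is the Jacobian of the map between the fibers. Hence $j_g\equiv1$ for all $g$. This fails for $g=\operatorname{diag}(1,2,\frac12,1,\dots,1)$ at the fixed point $x=e_1$, where the derivative is not conformal.
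\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:semigroup}]
Given $\delta>0$, we may assume that $h=f_1\circ f_2$ satisfies $|J_h-1|\leq\delta$. Put $a=m(A)$. Since $h(A)\subset f_1(A)\subset A$ and $\int(J_h-1)\,dm=0$,
\[
m(A\setminus f_1(A))\leq\int_A(1-J_h)\,dm=\int_{M\setminus A}(J_h-1)\,dm\leq\delta\min(a,1-a).
\]
The same bound holds for $f_3$. Apply (\ref{eq:gap}) to the pair $(f_1,f_3)$ and the indicator function of $A$. We get $a(1-a)\leq C\delta\min(a,1-a)$, with $C$ independent of $\delta$. For small $\delta$ this forces $a\in\{0,1\}$.
\end{proof}

\section{Proof of Theorems \ref{theo:criterion} and \ref{theo:circle}}\label{sec:proof2}

\begin{proof}[Proof of Theorem \ref{theo:criterion}]
We pass from symbols to quadratic forms, perturb, and conclude by compactness.

Consider the linear subspace
\[
V=\Big\{\sum_{i=1}^k(L_{g_i}p_i-p_i):\ p_1,\dots,p_k\in C(S^*M)\Big\}
\]
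of the space of real continuous functions on $S^*M$. Suppose that $V$ did not meet the open convex cone of strictly positive functions. By the Hahn--Banach theorem, some non-zero positive functional would vanish on $V$. After normalization it would be a $J$-conformal probability measure, which is excluded. By scaling and approximation, there are therefore smooth real functions $p_i$ with
\begin{equation}\label{eq:symbols}
\sum_{i=1}^k(L_{g_i}p_i-p_i)\geq4 .
\end{equation}
Choose $P_i\in\Psi^0$ with principal symbol $p_i$, and write $q_i=q_{P_i}$.

Let $\tilde g_i$ be smooth diffeomorphisms with $h_i'=g_i\circ\tilde g_i^{-1}\in\cN_\epsilon$. If $\bff\in\cU_\epsilon(\bg)$, then $f_i=h_i\circ h_i'\circ\tilde g_i$ with $h_i\in\cN_\epsilon$. The bi-Lipschitz constants of all these maps are bounded in terms of $\bg$. Two applications of Lemma \ref{lem:commutator} give
\begin{equation}\label{eq:perturb}
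\sum_{i=1}^k\big|q_i(u\circ f_i^{-1})-q_i(u\circ\tilde g_i^{-1})\big|\leq C_1\epsilon\|u\|^2 .
\end{equation}
Here $C_1$ depends on $\bg$ and on the $P_i$, but not on $\epsilon$ or on the $\tilde g_i$.

Fix a small $\epsilon\leq1/C_1$. Then fix the $\tilde g_i$ so $C^1$-close to the $g_i$ that $h_i'\in\cN_\epsilon$ and
\[
\sum_{i=1}^k(L_{\tilde g_i}p_i-p_i)\geq3 .
\]
This is possible by (\ref{eq:symbols}). The left-hand side is the principal symbol of $\sum_i(P_i^{\tilde g_i}-P_i)$. By (\ref{eq:egorov}) and (F3),
\[
\sum_{i=1}^k\big(q_i(u\circ\tilde g_i^{-1})-q_i(u)\big)\geq2\|u\|^2-C\|u\|_{-1}^2 .
\]
Together with (\ref{eq:perturb}), this gives, for all $\bff\in\cU_\epsilon(\bg)$,
\[
\|u\|^2\leq\sum_{i=1}^k\big(q_i(u\circ f_i^{-1})-q_i(u)\big)+C\|u\|_{-1}^2 .
\]
The $P_i$ are bounded and the $f_i$ are uniformly bi-Lipschitz. Hence the sum on the right is at most $C\|u\|\sum_i\|u\circ f_i-u\|$. Since $\|u\|_{-1}\leq\|u\|$, we obtain (\ref{eq:fredholm}).

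By (\ref{eq:fredholm}), every $\bff$-invariant function satisfies $\|u\|\leq C\|u\|_{-1}$. The dimension of the space of such functions is therefore at most the number of eigenvalues of $1+\Delta$ that do not exceed $C^2$. This bounds the number of ergodic components.

Suppose finally that $\bg$ is ergodic but has no stable gap. Then there are $\bff^{(j)}\in\cU_{1/j}(\bg)$ and $u_j\in L^2(m)$ with
\[
\int u_j\,dm=0,\qquad\|u_j\|=1,\qquad\|u_j\circ f_i^{(j)}-u_j\|\to0\quad(1\leq i\leq k).
\]
Passing to a subsequence, $u_j$ converges weakly in $L^2$, and so in the norm $\|\cdot\|_{-1}$, to a function $u$ of mean zero. By (\ref{eq:fredholm}), $u\neq0$.

For a continuous function $\phi$ and $f=f_i^{(j)}$ we have
\[
\langle u_j\circ f,\phi\rangle=\langle u_j,(\phi\circ f^{-1})J_{f^{-1}}\rangle .
\]
As $j\to\infty$, the function $(\phi\circ f^{-1})J_{f^{-1}}$ converges in $L^\infty$ to $(\phi\circ g_i^{-1})J_{g_i^{-1}}$. Thus $u_j\circ f_i^{(j)}$ converges weakly to $u\circ g_i$, and so $u\circ g_i=u$ for all $i$. This contradicts the ergodicity of $\bg$.
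\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:circle}]
The second assertion follows from the first and from Theorem \ref{theo:main}. For the first, we use the complete metric
\[
d(\bg,\bg')=\max_i\Big(\sup_x\operatorname{dist}(g_ix,g_i'x)+\sup_x\big|\log J_{g_i}(x)-\log J_{g_i'}(x)\big|\Big),
\]
which induces the $C^1$ topology on $\Diff^1(\T)^k$. The following lemma replaces an almost invariant function by a much more invariant one, and keeps the two close in $L^1$.

\begin{lemma}\label{lem:step}
Let $\bg\in\Diff^1(\T)^k$ and $\sigma\in C(\T)$, with $|\sigma|\leq1$ and $|\sigma\circ g_i-\sigma|<\delta$ for all $i$. Let $0<\epsilon<1$ and $\eta>0$. There are $\bg'\in\Diff^1(\T)^k$ and $\sigma'\in C(\T)$, with $|\sigma'|\leq1$, such that
\begin{itemize}
\item[(a)] $|\sigma'\circ g_i'-\sigma'|<\eta$ for all $i$, and $\int(1-|\sigma'|)\,dm<3\eta$;
\item[(b)] $d(\bg,\bg')\leq(\delta+3\eta)/\epsilon$;
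\item[(c)] $\|\sigma'-\sigma\|_1\leq2\int(1-|\sigma|)\,dm+2\epsilon+5\eta$.
\end{itemize}
If $\sigma=0$, then $\sigma'$ can be taken to have mean zero.
\end{lemma}

\begin{proof}
Approximate each $g_i$ by a piecewise affine homeomorphism $\ell_i$ whose graph has rational vertices. If the subdivision is fine enough, then $d(\boldsymbol\ell,\bg)<\eta/2$, where one-sided derivatives are used at the vertices, and $|\sigma\circ\ell_i-\sigma|<\delta$.

Apply Lemma \ref{lem:affine} to the affine pieces, over $[0,1]$, of lifts of the $\ell_i$. Put $\varphi(x)=\Phi(Nx)$, where $N$ is a large multiple of $N_0$. Then $|\varphi\circ\ell_i-\varphi|<\eta$ everywhere. Now mollify the lifts at a small scale, depending on $N$. We obtain smooth diffeomorphisms $\tilde g_i$ with
\[
d(\tilde\bg,\bg)<\eta,\qquad|\sigma\circ\tilde g_i-\sigma|<\delta,\qquad|\varphi\circ\tilde g_i-\varphi|<\eta .
\]

Next we change coordinates so as to favor the points at which $\varphi$ and $\sigma$ have the same sign. Let
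\[
\rho=1+(1-\epsilon)\sigma\varphi\in[\epsilon,2],\qquad
h(x)=\frac{\int_0^x\rho\,dm}{\int_0^1\rho\,dm},
\]
and put $g_i'=h\circ\tilde g_i\circ h^{-1}$ and $\sigma'=\varphi\circ h^{-1}$. The map $h$ is a $C^1$ diffeomorphism of $\T$. Since $\Phi$ has mean zero, $\varphi$ tends weakly to $0$ as $N\to\infty$. Hence $\int\rho\,dm\to1$, and $h\to\id$ uniformly. Below, $o(1)$ refers to $N\to\infty$.

The first part of (a) is preserved by conjugation. The second follows from
\[
\int(1-|\sigma'|)\,dm=\frac{\int(1-|\varphi|)\rho\,dm}{\int\rho\,dm}\leq2\eta+o(1).
\]

For (b), we have
\[
\log J_{g_i'}(hx)=\log J_{\tilde g_i}(x)+\log\rho(\tilde g_ix)-\log\rho(x).
\]
Since $\rho\geq\epsilon$, the difference of the last two terms is at most $(\delta+\eta)/\epsilon$ in absolute value. The maps $\tilde g_i$ are Lipschitz uniformly in $N$, and $\log J_{g_i}$ is uniformly continuous. Therefore
\[
d(\bg,\bg')\leq\eta+(\delta+\eta)/\epsilon+o(1),
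\]
which gives (b) for large $N$.

For (c), a change of variables gives
\[
\|\sigma'-\sigma\|_1=\int|\varphi-\sigma|\,\rho\,dm+o(1).
\]
At a given point, let $s\in\{\pm1\}$ be the sign of $\varphi$, and put $y=s\sigma$. Then $|\varphi-s|=1-|\varphi|$ and $|s-\sigma|=1-y$, so that
\begin{align*}
|\varphi-\sigma|\,\rho&\leq(1-y)\big(1+(1-\epsilon)y\big)+4(1-|\varphi|)\\
&\leq1-y^2+2\epsilon+4(1-|\varphi|).
\end{align*}
Since $1-y^2\leq2(1-|\sigma|)$, integration gives (c) for large $N$.

If $\sigma=0$, then $h=\id$ and $\sigma'=\varphi$ has mean zero.
\end{proof}

Let $\bg^{(0)}\in\Diff^1(\T)^k$ be arbitrary, and let $0<\alpha\leq1/10$. Put $\epsilon_j=\alpha2^{-j}$ and $\sigma_0=0$. For $j\geq0$, apply Lemma \ref{lem:step} to $(\bg^{(j)},\sigma_j)$ with
\[
\delta=\epsilon_j^2,\qquad\epsilon=\epsilon_j,\qquad\eta=\epsilon_{j+1}^2,
\]
and call the result $(\bg^{(j+1)},\sigma_{j+1})$. Part (a) provides the hypothesis for the next step. We have $\int\sigma_1\,dm=0$, and
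\[
d(\bg^{(j)},\bg^{(j+1)})\leq2\epsilon_j\quad(j\geq0),\qquad
\|\sigma_{j+1}-\sigma_j\|_1\leq3\epsilon_j\quad(j\geq1).
\]
Thus $\bg^{(j)}$ converges to a tuple $\bg\in\Diff^1(\T)^k$ with $d(\bg,\bg^{(0)})\leq4\alpha$, and $\sigma_j$ converges in $L^1$ to a function $\sigma$. By (a), $|\sigma|=1$ almost everywhere. On the other hand,
\[
\Big|\int\sigma\,dm\Big|\leq\sum_{j\geq1}3\epsilon_j=3\alpha<1 .
\]
So $\sigma$ is not constant.

It remains to see that $\sigma$ is invariant. The maps $g_i^{(j)}$ are uniformly bi-Lipschitz, so
\[
\|\sigma\circ g_i-\sigma\|_1\leq\|\sigma\circ g_i-\sigma\circ g_i^{(j)}\|_1+C\|\sigma-\sigma_j\|_1+\epsilon_j^2 .
\]
The first term on the right tends to $0$, as one sees by approximating $\sigma$ in $L^1$ by a continuous function. So do the other two. Hence $\sigma\circ g_i=\sigma$ for all $i$, and $\bg$ is not ergodic. Since $\alpha$ can be arbitrarily small, the theorem follows.
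\end{proof}

\end{document}
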